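\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ch}{\textsc{Consensus-Halving}}
\newcommand{\cd}{\textsc{Consensus-$1/p$-Division}}
\newcommand{\ns}{\textsc{Necklace-Splitting}}
\newcommand{\lonely}{\textsc{Lonely}$_p$}
\newcommand{\val}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Consensus Division is PPA-$p$-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

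\begin{document}
\maketitle

\begin{abstract}
\noindent
Filos-Ratsikas and Goldberg proved that \ch\ is PPA-complete. We extend their theorem to any prime number $p$ of parts: \cd\ is PPA-$p$-complete, even with constant error and with valuations that are uniform on at most two intervals. It follows that \ns\ with $p$ thieves is PPA-$p$-complete, as they conjectured. We also show that \ch\ itself remains PPA-complete, with inverse-polynomial error, when every valuation is uniform on a single interval.
\end{abstract}

\paragraph{Keywords:} TFNP; PPA-$p$; consensus division; necklace splitting

\section{Introduction}

Total search problems in NP are classified by the arguments that guarantee their solutions. For a prime $p$, Papadimitriou's class PPA-$p$ \cite{Pap} corresponds to counting modulo $p$: a set whose size is not divisible by $p$ cannot be partitioned into groups of size $p$. The class PPA is the case $p=2$. Its first complete problem with no circuit in the input was \ch, by a theorem of Filos-Ratsikas and Goldberg \cite{FG18}.

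\ch\ is the case $p=2$ of \cd. Here $n$ agents have valuations on an interval. We may make $(p-1)n$ cuts and give each piece one of $p$ labels, and every agent must value the $p$ resulting portions equally, up to an error $\eps$. A solution always exists \cite{Alon,SS}. The discrete version is \ns\ with $p$ thieves, which was conjectured in \cite{FG19} to be PPA-$p$-complete.

Call a valuation \emph{single-block} if it is uniform on one interval, and \emph{two-block} if it is uniform on a union of at most two intervals. We prove the following.

\begin{theorem}\label{thm:main}
For every prime $p$ there is a constant $\eps_p>0$ such that $\eps_p$-\cd\ is PPA-$p$-complete, even for two-block valuations.
\end{theorem}

\begin{theorem}\label{thm:necklace}
For every prime $p$, \ns\ with $p$ thieves is PPA-$p$-complete.
\end{theorem}

\begin{theorem}\label{thm:single}
$\eps$-\ch\ is PPA-complete for single-block valuations and inverse-polynomial $\eps$.
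\end{theorem}

\subsection{Related work}

The hardness result of \cite{FG18}, which followed a PPAD-hardness result \cite{FFGZ}, requires exponentially small $\eps$. It was extended to inverse-polynomial $\eps$ in \cite{FG19}, which settled \ns\ for two thieves. Filos-Ratsikas, Hollender, Sotiraki and Zampetakis \cite{FHSZ23} obtained hardness for two-block valuations and inverse-polynomial $\eps$. Deligkas, Fearnley, Hollender and Melissourgos \cite{DFHM} obtained it for every $\eps<1/5$, with valuations uniform on three intervals. To our knowledge these are the strongest earlier results for $p=2$.

For single-block valuations we know of no earlier hardness result. There are algorithms \cite{FHSZ23} for $\eps=1/2$, for bounded overlap between the intervals, and for $2n-O(1)$ cuts. Thus Theorem~\ref{thm:single} reduces the number of blocks to the minimum, and Theorem~\ref{thm:main} reduces it from three to two for constant error. Our constant $\eps_2$ is small, and we do not improve the threshold $1/5$.

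Much less was known for odd $p$. The classes PPA-$p$ were developed by G\"o\"os et al.\ \cite{GKSZ} and Hollender \cite{Hol}. Membership of \cd\ and of $p$-thief \ns\ in PPA-$p$ was proved in \cite{FHSZ21}. That paper leaves PPA-$p$-hardness open, and even PPAD-hardness for $p\ge5$; see also \cite{Hav}. The only hardness result we know of is PPAD-hardness for $p=3$ and exponentially small $\eps$ \cite{FHSZ23}. Alon and Graur \cite{AG} give efficient algorithms that use more cuts, and Goldberg and Li \cite{GL} study division into two unequal parts.

\subsection{Overview of the proof}

We keep the architecture of \cite{FG18}. Agents simulate gates, and each of them forces her share of the cuts into her own territory. The few remaining \emph{stray} cuts are tolerated by averaging over many copies of a circuit, an idea that goes back to \cite{DGP}. As in \cite{FHSZ23}, each copy works relative to its own reference for the labels. As in \cite{DFHM}, constant error is obtained by letting the copies give feedback in all coordinates at once. Two further obstacles arise for odd $p$.

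The first is that the problem is symmetric under all permutations of the labels, whereas the known topological PPA-$p$-complete problems \cite{FHSZ21} have only cyclic symmetry. We build a hard problem with the full symmetry. We begin with a planar vector field, drawn along paths in the manner of \cite{CD}, whose unwanted zeros all have degree $\pm p$. Such a zero looks like $y^p$. We replace it by $\prod_c(y-z_c)$, where the complex number $z_c$ records how much of two fixed intervals has label $c$. The product does not depend on the names of the labels, but each of its zeros singles out a label. One additional agent can therefore reject all these zeros. She is the only agent in the construction who forces no cuts, so there are at most $p-1$ stray cuts.

The second obstacle concerns the gates. An agent who forces $p-1$ cuts into an interval does not control the order of the labels there. If labels $a$ and $b$ are neighbours, trading some of $a$ for some of $b$ moves only the cut between them. If they are neighbours in every gate, the other labels never learn of the trade. We prevent this by adding an agent whose value is interleaved with many such intervals. (Interleaved valuations also appear in the lower bounds of \cite{GL}.) For a given $k$ with $1<k<p$, she ensures that no set of $k$ labels is consecutive in all of the intervals. The reason is that $k$ does not divide $p$. After $p-2$ rounds a signal has reached every label, and we can then simulate Boolean gates exactly.

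Theorem~\ref{thm:single} uses a separate idea. A single-block agent can only say that the running difference between the two labels takes the same value at two points. We show that such equations suffice to copy the label of a bead to a place where it is added to a running total.

\section{Preliminaries}\label{sec:prelim}

Throughout, $p$ is a fixed prime and $[p]=\{1,\dots,p\}$ is the set of labels.

\subsection{The Consensus Division problem}

\begin{definition}
An instance of $\eps$-\cd\ consists of $n$ probability measures $\mu_1,\dots,\mu_n$ on an interval, with step-function densities given by rational data. A solution cuts the interval at no more than $(p-1)n$ rational points and labels the pieces. Writing $A_c$ for the part labelled $c$, it must satisfy $|\mu_i(A_c)-\mu_i(A_{c'})|\le\eps$ for all $i,c,c'$.
\end{definition}

In \ns\ with $p$ thieves we are given a sequence of beads in $n$ colours, with the number of each colour divisible by $p$. We must share every colour equally among $p$ labels, using at most $(p-1)n$ cuts between beads.

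\begin{theorem}[\cite{FHSZ21}]\label{thm:member}
$\eps$-\cd\ and \ns\ with $p$ thieves belong to PPA-$p$.
\end{theorem}

We discard unnecessary cuts, so a cut is a point where the label changes. An interval is \emph{pure} if its interior contains no cut.

Let $V=\{x\in\R^p:\sum_c x_c=0\}$, and let $\|\cdot\|$ be the maximum norm. For $S\subseteq[p]$ put $x(S)=\sum_{c\in S}x_c$. Let $\gamma_c\in V$ be the $c$th unit vector minus $(1/p,\dots,1/p)$. A \emph{signal} is a step function $w$, possibly negative in places. Its \emph{mass} is $|w|=\int|w(t)|\,dt$. Its \emph{value} in a given division is the vector $\val w\in V$ with
\[
\val{w}_c=\int_{A_c}w-\frac1p\int w .
\]
The value is linear in $w$, and $\|\val w\|\le|w|$. A pure interval $I$ with label $c$ has $\val{\one_I}=|I|\gamma_c$.

\begin{lemma}\label{lem:force}
Let $B$ be a union of $m$ disjoint open intervals of length $\beta$, where $p\nmid m$. If $\|\val{\one_B}\|<\beta/p^2$, then $B$ contains at least $p-1$ cuts.
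\end{lemma}

\begin{proof}
Join two labels if they meet at a cut in $B$. With fewer than $p-1$ cuts this graph has a component $S\ne[p]$. Each of the $m$ intervals is labelled entirely inside $S$ or entirely outside it. Hence $\val{\one_B}(S)=\beta(k-m|S|/p)$ for an integer $k$. Since $p\nmid m|S|$, this has absolute value at least $\beta/p$, contradicting the hypothesis.
\end{proof}

\paragraph{Signed instances.}
In a \emph{signed instance} each of the $n$ agents is a nonzero signal $w$. An $\eps$-solution is a division with at most $(p-1)n$ cuts in which $\|\val w\|\le\eps|w|$ for every agent. Rescaling an agent changes nothing. A solution of an ordinary instance is also a solution in this sense.

\begin{lemma}\label{lem:twoblock}
Let $0<\eps<1$ and $h=2p^2$. Finding an $\eps$-solution of a signed instance, whose step functions have integer heights given in unary, reduces in polynomial time to $\eps'$-\cd\ with two-block valuations, where $\eps'=\eps/(2(h+1)^2)$.
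\end{lemma}

\begin{proof}
To \emph{negate} an interval $I$, take a fresh interval $H$ of length $h|I|$ to the right of the original domain, and add a helper agent uniform on $I\cup H$. In a solution,
\[
\|\val{\one_H}+\val{\one_I}\|\le\eps'(h+1)|I|<|I|.
\]
So $\|\val{\one_H}\|<2|I|=|H|/p^2$, and the interior of $H$ contains $p-1$ cuts by Lemma~\ref{lem:force}.

Write an agent as $w=\sum_k\sigma_k\one_{I_k}$, with polynomially many terms, $\sigma_k=\pm1$ and $\sum_k|I_k|=|w|$. Negate $I_k$ once if $\sigma_k=-1$ and twice in succession if $\sigma_k=1$. The resulting interval $H_k$ satisfies
\[
\|\val{\one_{H_k}}-\sigma_k\val{\one_{I_k}}\|\le\eps'(h+1)^2|I_k|.
\]
Place the $H_k$ next to each other, and replace $w$ by an agent uniform on their union, which is an interval of length at most $h^2|w|$. Then $\|\val w\|\le2(h+1)^2\eps'|w|=\eps|w|$. Each helper forces $p-1$ cuts into her own fresh interval, so at most $(p-1)n$ cuts remain for the original domain.
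\end{proof}

\subsection{The \lonely\ problem}

\begin{definition}
An instance of \lonely\ consists of an integer $N\equiv1\pmod p$ in binary, and a circuit that maps each $v\in\{0,\dots,N-1\}$ to a set $E(v)$ of at most $p$ such elements. An element $v$ is \emph{matched} if $|E(v)|=p$, $v\in E(v)$, and $E(v')=E(v)$ for all $v'\in E(v)$. A solution is an unmatched element.
\end{definition}

\begin{theorem}[\cite{GKSZ}; see also \cite{Hol}]\label{thm:lonely}
\lonely\ is PPA-$p$-complete.
\end{theorem}

In \cite{GKSZ} the ground set has size a power of $p$, with between $1$ and $p-1$ elements set aside. Removing those elements and taking a suitable number of disjoint copies gives the form above.

\subsection{Organization of the paper}

Section~\ref{sec:fix} turns \lonely\ into a symmetric fixpoint problem. Section~\ref{sec:construct} encodes that problem as a signed instance, and Section~\ref{sec:proof} proves the encoding correct. Section~\ref{sec:necklace} deals with necklaces and single-block valuations.

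\section{Reducing from \lonely\ to a Symmetric Fixpoint Problem}\label{sec:fix}

Permutations of the labels act on $V$ by permuting coordinates, and on powers of $V$ factor by factor.

\begin{definition}
Let $D=\{(u,x)\in V^2\times V^r:\frac1{2p}\le\|u\|\le1,\ \|x\|\le1\}$. A \emph{symmetric system} with constants $(\lambda,\Lambda,\delta)$ is a pair of $\Lambda$-Lipschitz maps $\Phi:D\to V^r$ and $\Gamma:D\to V$ that commute with all permutations of the labels, with $\|\Phi\|\le\lambda$ everywhere. A \emph{solution} is a point of $D$ with
\[
\|\Phi(u,x)-x\|\le\delta\quad\text{and}\quad\|\Gamma(u,x)\|\le\delta .
\]
\end{definition}

Call a map associated with a \lonely\ instance \emph{efficient} if it can be evaluated to any fixed accuracy in polynomial time, given the instance.

\begin{proposition}\label{prop:system}
For every rational $\lambda\in(0,1)$ there are $\Lambda,\delta>0$, depending only on $p$ and $\lambda$, with the following property. Every \lonely\ instance has an efficient symmetric system with constants $(\lambda,\Lambda,\delta)$ and $r=O(\log N+1)$, such that any rational solution yields an unmatched element in polynomial time.
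\end{proposition}

The proof has three steps. In the first two, the parameter $u$ is represented by a point of
\[
Z=\Big\{z\in\C^p:\ \sum_c z_c=0,\ \ \tfrac1{64p}\le\max_c|z_c|\le\tfrac1{16}\Big\}.
\]

\subsection{A planar vector field}

\begin{lemma}\label{lem:plane}
There are efficient maps $h:\C\times Z\to\C$ and $g:\C\times Z\to V$, and a constant $\delta_1>0$ depending only on $p$, such that:
\begin{enumerate}
\item[(a)] $h$ and $g$ are bounded and Lipschitz, with constants depending only on $p$;
\item[(b)] permuting the coordinates of $z$ leaves $h$ unchanged and permutes those of $g$ accordingly;
\item[(c)] $h(\omega,z)=-\omega/|\omega|$ whenever $|\re\omega|\ge N+1$ or $|\im\omega|\ge N+1$;
\item[(d)] if $|h(\omega,z)|\le\delta_1$ and $\|g(\omega,z)\|\le\delta_1$, then $|\omega-(v+1+iv)|\le1/4$ for an unmatched $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Paths.} Tile the plane by unit square cells, with cell $(k,l)$ centred at $k+il$. Partition $\{1,\dots,N-1\}$ into groups of $p$ consecutive elements. Let $q(v)$ be the least element of the group of $v$, and put $q(0)=0$. Let $t(v)=\min E(v)$ if $v$ is matched, and $t(v)=v$ otherwise. For each $v$, draw a directed path of cells with three straight legs, some possibly empty:
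\[
(0,q(v))\ \to\ (0,v)\ \to\ (t(v)+1,v)\ \to\ (t(v)+1,t(v)).
\]
Paths may overlap and cross. Only path $l$ moves horizontally in row $l$. The paths that move vertically at a given place in column $0$ belong to one group, and those that do so in column $k\ge1$ belong to $E(k-1)$. So the net number of paths crossing any side of a cell is at most $p$ in absolute value, and can be computed in polynomial time.

Let $d$ be the number of paths that end in a cell minus the number that start there. Then $d=-1$ at the origin, and $d=1$ at $(v+1,v)$ for each unmatched $v$. In all other cells $d\in\{0,p,-p\}$. The only path meeting the origin cell is path $0$, which leaves through the right side.

\emph{The field.} Define a map $\Psi$ from the sides of the cells to the unit circle. It equals $1$ at all corners. Along a directed side it makes $k$ turns at uniform speed, where $k$ is the net number of paths crossing that side from right to left. Its winding number around a cell is then $d$.

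Consider a cell other than the origin cell, and let $y$ be $\omega$ minus its centre. If $d=0$, extend $\Psi$ over the cell as a Lipschitz map into the unit circle, taking $\Psi\equiv1$ if no path meets the cell. If $d\ne0$, extend it as a Lipschitz map into the unit circle on the part $|y|\ge1/4$, with $\Psi=(y/|y|)^d$ on $|y|=1/4$. These extensions exist because the winding numbers agree: one interpolates the arguments linearly along rays. There are finitely many boundary patterns, and we fix one extension for each.

Let $\chi(y)=\min(1,\max(0,2-8|y|))$. In the disc $|y|\le1/4$ put
\[
\Psi=4y\ \ (d=1),\qquad
\Psi=\prod_{c=1}^p4\big(y-\chi(y)z_c\big)\ \ (d=p),
\]
and use the complex conjugate of the product when $d=-p$. These formulas agree with $(y/|y|)^d$ on $|y|=1/4$.

Outside the origin cell put $h=-\Psi\,\omega/|\omega|$. On the boundary of the origin cell this is a fixed map of winding number $-1+1=0$. Extend it over that cell by a fixed Lipschitz map into the unit circle. Finally, in the cells with $d=\pm p$ put
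\[
g_c=\chi(y)\Big(|y-z_c|-\frac1p\sum_{c'}|y-z_{c'}|\Big),
\]
and put $g=0$ elsewhere. Properties (a)--(c) follow from the construction. So does efficiency, since apart from the factor $\omega/|\omega|$ there are only finitely many kinds of cell.

For (d), take $\delta_1<1$. Then $|h|\le\delta_1$ places $\omega$ in the disc of a cell with $d\in\{1,p,-p\}$, and we must exclude $d=\pm p$. In that case some $c$ has $|y-\chi(y)z_c|\le\tau$, where $\tau=\delta_1^{1/p}/4$. If $\tau\le1/16$, this gives $|y|\le1/8$, so $\chi(y)=1$ and $|y-z_c|\le\tau$. The points $z_{c'}$ have mean zero, so their diameter is at least $1/(64p)$, and one of them has $|z_{c'}-z_c|\ge1/(128p)$. Hence
\[
g_{c'}-g_c\ge\frac1{128p}-2\tau .
\]
For small enough $\delta_1$ this exceeds $2\delta_1$, contradicting $\|g\|\le\delta_1$.
\end{proof}

\subsection{Removing the exponential precision}

The field $h$ occupies an exponentially large square. We now represent a point of that square by many bounded variables, each needed only to constant accuracy. Repeated doubling of an angle serves the purpose of the snake embeddings of \cite{CDT,FG19}.

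\begin{lemma}\label{lem:double}
There are $M=O(\log N+1)$, efficient maps $F:\R^M\times Z\to[-1,1]^M$ and $g^*:\R^M\times Z\to V$, and a constant $\delta_2>0$ depending only on $p$, such that $F,g^*$ satisfy (a) and (b) of Lemma~\ref{lem:plane} in place of $h,g$. Moreover, from any rational $(y,z)$ with $\|F(y,z)-y\|\le\delta_2$ and $\|g^*(y,z)\|\le\delta_2$ we can compute an unmatched element in polynomial time.
\end{lemma}

\begin{proof}
Take the least $m$ with $2^m\ge2(N+1)$. Write $y=(s,s',\zeta_1,\dots,\zeta_m,\zeta'_1,\dots,\zeta'_m)$, with $s,s'$ real and the rest complex, so that $M=4m+2$. Put
\[
\zeta_0=e^{2\pi is/8},\qquad \zeta'_0=e^{2\pi is'/8},\qquad \sq(\zeta)=\frac{\zeta^2}{\max(|\zeta|^2,1/4)}.
\]
The map $\sq$ is Lipschitz and has modulus at most $1$. For $|\zeta|\ge1/2$ it is the unit vector with twice the argument of $\zeta$. Let $\Delta(y)$ be the largest of the numbers $|\zeta_j-\sq(\zeta_{j-1})|$ and $|\zeta'_j-\sq(\zeta'_{j-1})|$ for $1\le j\le m$.

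Suppose that $\Delta(y)\le1/100$. By induction $|\zeta_j|\ge0.99$ for all $j$. So, starting from $\sigma_0=s/8$, there are unique reals $\sigma_j$ with
\[
\zeta_j=|\zeta_j|e^{2\pi i\sigma_j},\qquad|\sigma_j-2\sigma_{j-1}|\le1/500 .
\]
Define $\sigma'_j$ in the same way, and let $\omega(y)=8(\sigma_m+i\sigma'_m)$. Summing a geometric series gives
\begin{equation}\label{eq:shadow}
|2^{-m}\re\omega(y)-s|<0.02,\qquad|2^{-m}\im\omega(y)-s'|<0.02 .
\end{equation}
We can compute $\omega(y)$ to any fixed accuracy in polynomial time. Indeed, $\zeta_j$ gives $\sigma_j$ modulo $1$, and a rough value of $\sigma_{j-1}$ determines the missing integer.

Suppose that $\hat y$ also has $\Delta(\hat y)\le1/100$, and that $e=\|y-\hat y\|\le1/100$. We claim that $|\sigma_j-\hat\sigma_j|\le e$ for all $j$. This is clear for $j=0$. If it holds for $j-1$, then $|\sigma_j-\hat\sigma_j|\le2e+2/500<1/2$. So $|\sigma_j-\hat\sigma_j|$ is the angle between $\zeta_j$ and $\hat\zeta_j$, measured in turns, which is at most $e$. The same holds for the $\sigma'_j$. Thus $|\omega(y)-\omega(\hat y)|\le16e$, however large $m$ is.

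Let $\psi(y)=\min(1,\max(0,2-200\Delta(y)))$, and put
\[
h^*(y,z)=\psi(y)\,h(\omega(y),z),\qquad g^*(y,z)=\psi(y)\,g(\omega(y),z),
\]
both being zero when $\Delta(y)\ge1/100$. These maps are Lipschitz with constants depending only on $p$. For two nearby points with $\Delta<1/100$ this follows from the claim. If one point has $\Delta\ge1/100$, it follows because $\psi$ is Lipschitz and vanishes there. For distant points it follows from boundedness.

Writing $\clip$ for projection onto $[-1,1]$, define $F$ by
\[
s\mapsto\clip(s+\re h^*),\quad s'\mapsto\clip(s'+\im h^*),\quad
\zeta_j\mapsto\sq(\zeta_{j-1}),\quad\zeta'_j\mapsto\sq(\zeta'_{j-1}).
\]
Let $\delta_2=\frac12\min(\delta_1,1/200)$, and let $(y,z)$ be as in the statement. Then $\Delta(y)\le1/200$, so $\psi(y)=1$. Also $|s|,|s'|\le1+\delta_2$.

If $s\ge0.9$, then \eqref{eq:shadow} gives $\re\omega\ge0.88\cdot2^m\ge N+1$ and $|\omega|<1.5\cdot2^m$. By (c), $-1\le\re h<-1/2$, so $F$ moves $s$ by more than $1/2$, a contradiction. The three analogous cases are the same, so $|s|,|s'|<0.9$. The clipping is therefore inactive, and $|h|\le\sqrt2\,\delta_2\le\delta_1$. By (d), rounding an approximation of $\omega(y)$ to the nearest cell centre reveals an unmatched element.
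\end{proof}

\subsection{Representing scalars by labels}

A vector of $V$ changes when labels are renamed, but a scalar should not. We therefore store each scalar as a multiple of $u$.

\begin{proof}[Proof of Proposition~\ref{prop:system}]
Let $r=2M$, and write $x=(x_1,\dots,x_M)$ with $x_k\in V^2$. For $u=(u^1,u^2)$ put
\[
z_c=\frac{u^1_c+iu^2_c}{32},\qquad
y_k=\frac{x_k\cdot u}{\lambda\,u\cdot u},\qquad
\Phi_k=\lambda F_k(y,z)\,u,\qquad \Gamma=g^*(y,z).
\]
On $D$ we have $z\in Z$ and $u\cdot u\ge\|u\|^2\ge1/(4p^2)$. So $\Phi$ and $\Gamma$ are efficient, and Lipschitz with a constant depending only on $p$ and $\lambda$. They commute with permutations because $y$ is invariant, and $\|\Phi\|\le\lambda$. If $\|\Phi-x\|\le\delta$, then
\[
|y_k-F_k(y,z)|=\frac{|(x_k-\Phi_k)\cdot u|}{\lambda\,u\cdot u}\le\frac{2p\delta}{\lambda\|u\|}\le\frac{4p^2\delta}{\lambda}.
\]
Take $\delta=\lambda\delta_2/(4p^2)$ and apply Lemma~\ref{lem:double}.
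\end{proof}

\section{Construction of the Consensus Division Instance}\label{sec:construct}

Put $\kappa=1/(20p^3)$ and $\lambda=\kappa/(32p^2)$, and take the system $(\Phi,\Gamma)$ of Proposition~\ref{prop:system}. From now on we write $x=(x^1,\dots,x^r)$ and $\Phi=(\Phi^1,\dots,\Phi^r)$, with components in $V$. We construct a signed instance.

Let $L$ be a large integer not divisible by $p$, and put
\[
\eta=1/L,\qquad\eps=\eta^2,\qquad K=Lp(r+1).
\]
Constants hidden in $O(\cdot)$ depend on $p$ but not on $L$. We will need finitely many lower bounds on $L$, each depending only on $p$, so $\eps$ is a constant.

\subsection{Regions and agents}

The domain consists of the following disjoint parts:
\begin{itemize}
\item two unit intervals $I^1,I^2$, whose values represent $u$;
\item \emph{registers} $J^1,\dots,J^r$, whose values represent $x$;
\item one interval for each of $K$ \emph{circuit-encoders}.
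\end{itemize}
Each register is a \emph{comb}, and each circuit-encoder is built from combs. There is one agent for each comb. There are also \emph{monitor} agents inside the circuit-encoders, and a single \emph{free} agent.

\subsection{Useful gadgetry}

\paragraph{Combs.}
A comb $J$ is a fresh interval divided into $p+1$ open \emph{teeth} of length $1/(p+1)$, separated by $p$ open \emph{gaps} of length $1$. We write $\one_J$ for the indicator of its teeth. Closing up the gaps identifies the teeth with $[0,1]$, and gap $j$ then sits at $j/(p+1)$. To \emph{drive} $J$ by a signal $w$ with $|w|\le\kappa$ means to add the agent $\one_J-w$.

Let $G$ be a continuous piecewise-linear function on $[0,1]$ with $G(0)=G(1)=0$. We write $G'_J$ for the signal that equals the derivative of $G$ on the teeth of $J$, and zero elsewhere. Its mass is the total variation of $G$.

Each circuit-encoder has a \emph{reference comb}, driven by $0$. Let $\mathrm{ref}_\nu$ be the indicator of its gap $\nu$, for $\nu\in[p]$.

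\paragraph{The spreading gadget.}
This gadget makes a difference between two labels visible to all labels. Fix a function $G$ as above with
\[
G(j/p+d)=j|d|\qquad(1\le j<p,\ |d|\le2p\kappa),
\]
interpolated linearly elsewhere. Let $|G'|$ be its total variation, and put $C_2=2$ and $C_{k+1}=(2p+|G'|/\kappa)C_k$.

The input is a signal $w_2$ of mass at most $2$. For $k=2,\dots,p-1$, \emph{round $k$} does the following, with $\alpha=\kappa/C_k$ and $q=\lfloor p/k\rfloor$.
\begin{itemize}
\item Create $L$ combs, each driven by $\alpha w_k$.
\item Add a monitor agent $\one_X$, where $X$ is the union of gaps $k,2k,\dots,qk$ of all these combs.
\item Put $w_{k+1}=2p\,w_k+\frac1{\alpha L}\sum_JG'_J$, the sum being over these combs.
\end{itemize}
By induction $|w_k|\le C_k$. The output is $w_p$; for $p=2$ there are no rounds. Put
\[
\theta_k=(4p^2)^{2-k},\qquad\theta=\theta_p/p,\qquad C=\max(C_p,16p).
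\]
None of these constants depends on $L$.

\paragraph{The zero test.}
The inputs are a signal $w$ with $|w|\le C$ and an index $\nu\in[p]$. Let $\alpha=\kappa/(10pC)$. Create a comb $J$ driven by $\frac\kappa2\mathrm{ref}_\nu+\alpha w$.

Let $\varphi$ be $0$ on $[0,\alpha\theta/3]$, be $1$ on $[2\alpha\theta/3,\kappa/5]$, be $0$ at $\kappa/4$, and be linear in between. For $1\le j<p$ and $s\in\{0,1\}$ put
\[
H\Big(\frac jp+\frac\kappa2\Big(s-\frac jp\Big)+d\Big)=\Big(s-\frac jp\Big)\varphi(|d|)\qquad(|d|\le\kappa/4),
\]
and let $H$ vanish elsewhere. These $2(p-1)$ windows have disjoint interiors. The output is the signal $T_\nu(w)=H'_J$, which has mass at most $8p$.

\subsection{The circuit-encoders}

Fix a constant $R$, divisible by $p+1$, such that
\[
\frac{2p}R\le\frac1{2p}\quad\text{and}\quad(\Lambda+1)\frac{2p}R\le\frac\delta{2p}.
\]
Divide each of $I^1$, $I^2$ and the teeth of each register into \emph{slots} of length $1/R$. Divide every slot into $K$ equal open intervals, and give the $k$th of these to encoder $k$ as a \emph{probe}.

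Given labels for its probes, an encoder could estimate $(u,x)$ by averaging $\gamma_c$ over the $R$ labels $c$ seen in each of the $r+2$ sets. Let $\mathcal A$ be a polynomial-size circuit of OR and NOT gates that performs this calculation and then does the following. It evaluates $\Phi-x$ and $\Gamma$ at the estimate, with error at most $\delta/(2p)$. It outputs the set $B_0\subseteq[p]$ of positive coordinates of its approximation to $\Gamma$. For $1\le i\le r$, it outputs the set $B_i$ of positive coordinates of its approximation to $\Phi^i-x^i$. If the estimate is outside $D$, the output is arbitrary. The input of $\mathcal A$ has one bit for each probe $P$ and each $\nu\in[p]$, saying that the label of $P$ is not $\nu$.

Each encoder assigns a signal to every wire of $\mathcal A$, using fresh gadgets each time.
\begin{itemize}
\item For the input $(P,\nu)$, apply a spreading gadget to $RK\,\one_P-\mathrm{ref}_\nu$, and apply $T_1$ to the result.
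\item For an OR gate with input signals $w,w'$, use $T_1(w+w')$.
\item For a NOT gate with input signal $w$, use $T_1(\mathrm{ref}_1-w)$.
\end{itemize}
The $i$th output of encoder $k$ is $o_{k,i}=\sum_{\nu=1}^pT_\nu(w_{i,\nu})$, where $w_{i,\nu}$ is the signal of the wire saying that $\nu\in B_i$. It has mass at most $8p^2$.

\subsection{The feedback mechanism}

Let $o_i=\frac1K\sum_ko_{k,i}$. Register $J^i$ is driven by $4\lambda o_i$, which has mass at most $\kappa$. The free agent is $o_0$.

This completes the instance, which can be constructed in polynomial time. The heights of all its step functions are polynomially bounded and have a common denominator $O(K)$. After rescaling, Lemma~\ref{lem:twoblock} applies.

\section{Proof of the Reduction}\label{sec:proof}

Fix an $\eps$-solution of the signed instance. Put $u=(\val{\one_{I^1}},\val{\one_{I^2}})$ and $x^i=\val{\one_{J^i}}$.

\begin{theorem}\label{thm:sound}
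If $L$ is large enough, then $(u,x)$ is a solution of the symmetric system.
\end{theorem}

\subsection{Dealing with the stray cuts}

\begin{lemma}\label{lem:tight}
A comb $J$ driven by $w$ satisfies $\|\val{\one_J}-\val w\|\le2\eps$, and its teeth contain at least $p-1$ cuts. The set $X$ of each monitor contains at least $p-1$ cuts.
\end{lemma}

\begin{proof}
The agent $\one_J-w$ has mass at most $2$, which gives the first claim. Hence $\|\val{\one_J}\|\le2\kappa<1/((p+1)p^2)$, and Lemma~\ref{lem:force} applies to the $p+1$ teeth. The set $X$ consists of $qL$ unit intervals, and $p\nmid qL$. Also $\|\val{\one_X}\|\le\eps qL\le p\eta<1/p^2$, so Lemma~\ref{lem:force} applies again.
\end{proof}

The sets in this lemma are pairwise disjoint, and there is one for every agent except the free agent. Mark $p-1$ cuts in each of them, and call all other cuts \emph{stray}. There are at most $p-1$ stray cuts.

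Call an encoder \emph{reliable} if its interval contains no stray cut and its probes contain no cut. Call a comb \emph{clean} if it contains exactly $p-1$ cuts in total. In a reliable encoder all combs are clean, except for at most $p-1$ in each round of each spreading gadget, namely those containing the marked cuts of the monitor.

\begin{lemma}\label{lem:reliable}
We have $\|u\|\ge1/p$, and all but at most $\eta K$ encoders are reliable.
\end{lemma}

\begin{proof}
All cuts inside $I^1$ and $I^2$ are stray. So one of these intervals contains at most $\lfloor(p-1)/2\rfloor\le p-2$ cuts and misses some label. The corresponding coordinate of $u$ is $-1/p$.

An encoder can be spoiled only by a stray cut or by a marked cut of a register. There are at most $(p-1)(r+1)\le\eta K$ such cuts, and each spoils at most one encoder.
\end{proof}

\subsection{Correctness lemmas}

\begin{lemma}\label{lem:clean}
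In a clean comb $J$ every label occurs on exactly one piece. Let $\pi(1),\dots,\pi(p)$ be their order, and let $S_j=\{\pi(1),\dots,\pi(j)\}$. Put $t_j=j/p+\val{\one_J}(S_j)$ for $0\le j\le p$. Then the cuts are at $t_1,\dots,t_{p-1}$, we have $|t_j-j/p|\le2p\kappa$, and gap $j$ is pure with label $\pi(j)$. For every continuous piecewise-linear $G$ with $G(0)=G(1)=0$,
\begin{equation}\label{eq:read}
\val{G'_J}_{\pi(j)}=G(t_j)-G(t_{j-1}).
\end{equation}
\end{lemma}

\begin{proof}
All $p-1$ cuts lie in the teeth. Label $c$ covers length $1/p+\val{\one_J}_c\ge1/p-2\kappa>0$ of the teeth, so each label occurs once and the cuts are as stated. The point $j/(p+1)$ lies between $(j-1)/p$ and $j/p$, at distance at least $1/(p(p+1))>2p\kappa$ from both. So gap $j$ lies in the $j$th piece. Equation \eqref{eq:read} follows by integration, since $\int G'=0$.
\end{proof}

In a reliable encoder, let $\rho$ be the order of the labels in the reference comb. Then $\val{\mathrm{ref}_\nu}=\gamma_{\rho(\nu)}$. Different encoders may have different orders $\rho$.

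Call $y\in V$ \emph{small} if $\|y\|\le\theta/(4p)$, and \emph{spread} if $|y(S)|\ge\theta$ for every $S$ with $\emptyset\ne S\ne[p]$. The vectors $\gamma_c$ and $2\gamma_c$ are spread, since $\theta\le1/p$.

\begin{lemma}[Spreading]\label{lem:spread}
Consider a spreading gadget in a reliable encoder. If $\val{w_2}=0$, then $\val{w_p}$ is small. If $\val{w_2}=\gamma_a-\gamma_b$ with $a\ne b$, then $\val{w_p}$ is spread.
\end{lemma}

\begin{proof}
Consider round $k$, and write $y=\val{w_k}$ and $y'=\val{w_{k+1}}$. In a clean comb of this round, $t_j-j/p=\alpha y(S_j)+O(\eps)$. By \eqref{eq:read}, the label $c=\pi(j)$ has
\begin{equation}\label{eq:comb}
\tfrac1\alpha\val{G'_J}_c=j|y(S_j)|-(j-1)|y(S_{j-1})|+O(\eps)\ \ge\ |y(S_j)|-p|y_c|-O(\eps).
\end{equation}
This includes $j=1$ and $j=p$, because $y(S_0)=y(S_p)=0$. The combs that are not clean contribute $O(\eta)$ to $y'$ in total.

If $y=O(\eta)$, the equality in \eqref{eq:comb} gives $y'=O(\eta)$. This proves the first assertion.

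For the second, we prove the following by induction on $k$:
\begin{quote}
every coordinate $c\ne b$ of $\val{w_k}$ is at least $-O(\eta)$, and at least $k-1$ of these coordinates are at least $\theta_k$.
\end{quote}
This holds for $k=2$. Assume it for some $k<p$. For a clean comb $J$, let $S_{J,c}$ be the set of labels up to and including $c$ in its order. For $c\ne b$, the hypothesis gives $2py_c-p|y_c|\ge p\max(y_c,0)-O(\eta)$. So \eqref{eq:comb} yields
\begin{equation}\label{eq:round}
y'_c\ \ge\ p\max(y_c,0)+\frac1L\sum_{J\text{ clean}}|y(S_{J,c})|-O(\eta).
\end{equation}
Thus $y'_c\ge-O(\eta)$, and $y_c\ge\theta_k$ implies $y'_c\ge\theta_{k+1}$. It remains to gain one more label.

Let $U$ consist of $b$ and $k-1$ other labels $c$ with $y_c\ge\theta_k$. Since $p$ is prime and $1<k<p$, we have $qk\le p-1$. The monitor is satisfied, so the length of $X$ labelled in $U$ is
\[
\frac{qLk}p+\val{\one_X}(U)\ \le\ L-\frac Lp+1 .
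\]
Suppose that $U$ is consecutive in the order of a clean comb. Then one of its $k$ positions is a multiple of $k$, so that comb has a gap in $X$ with label in $U$. Hence at most $L-L/p+1$ clean combs have $U$ consecutive. At least $L-p+1$ combs are clean, so at least $L/p-p\ge L/(2p)$ clean combs do not have $U$ consecutive.

In each of these, some label outside $U$ has members of $U$ on both sides. A single label $c\notin U$ has this property in at least $L/(2p^2)$ clean combs. For such a comb, both $S_{J,c}$ and its complement meet $U$. Whichever of the two omits $b$ contains a coordinate of $y$ that is at least $\theta_k$, and its other coordinates are at least $-O(\eta)$. So $|y(S_{J,c})|\ge\theta_k-O(\eta)$. Now \eqref{eq:round} gives
\[
y'_c\ge\frac{\theta_k}{2p^2}-O(\eta)\ge\theta_{k+1},
\]
which completes the induction.

For $k=p$, every coordinate other than $b$ is at least $\theta_p\ge\theta$. Given a nonempty proper set $S$, either $S$ or its complement omits $b$. So $\val{w_p}$ is spread.
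\end{proof}

\begin{lemma}[Zero test]\label{lem:test}
In a reliable encoder, $\val{T_\nu(w)}=0$ if $\val w$ is small, and $\val{T_\nu(w)}=\gamma_{\rho(\nu)}$ if $\val w$ is spread.
\end{lemma}

\begin{proof}
The comb of the test is clean. Write $\gamma=\gamma_{\rho(\nu)}$. For $1\le j<p$ we have $\gamma(S_j)=s-j/p$, where $s\in\{0,1\}$ indicates whether $\rho(\nu)\in S_j$. Therefore
\[
t_j=\frac jp+\frac\kappa2\gamma(S_j)+d_j,\qquad|d_j-\alpha\val w(S_j)|\le2p\eps .
\]
In particular $|d_j|\le\alpha pC+2p\eps\le\kappa/5$, and so $H(t_j)=\gamma(S_j)\varphi(|d_j|)$.

If $\val w$ is small, then $|d_j|\le\alpha\theta/4+2p\eps\le\alpha\theta/3$, and every $H(t_j)$ is zero. If $\val w$ is spread, then $|d_j|\ge\alpha\theta-2p\eps\ge2\alpha\theta/3$, so $H(t_j)=\gamma(S_j)$. This last equation also holds for $j=0$ and $j=p$. In both cases \eqref{eq:read} gives the result.
\end{proof}

\begin{lemma}\label{lem:encoder}
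Put $e^0=\Gamma(u,x)$ and $e^i=\Phi^i(u,x)-x^i$ for $1\le i\le r$. Suppose that $e^i_c>\delta/p$ and $e^i_{c'}<-\delta/p$. Then every reliable encoder $k$ has $\val{o_{k,i}}_c-\val{o_{k,i}}_{c'}=1$.
\end{lemma}

\begin{proof}
A probe $P$ of the encoder is pure, say with label $a$. So $RK\,\one_P-\mathrm{ref}_\nu$ has value $\gamma_a-\gamma_{\rho(\nu)}$. Run $\mathcal A$ on the labels of the probes, renamed by $\rho^{-1}$. By Lemmas~\ref{lem:spread} and~\ref{lem:test} and induction along the circuit, a wire carrying $\beta\in\{0,1\}$ has a signal of value exactly $\beta\gamma_{\rho(1)}$. Hence
\[
\val{o_{k,i}}=\sum_{\nu\in B_i}\gamma_{\rho(\nu)} .
\]

Each of $I^1$, $I^2$ and the registers contains at most $2p-2$ cuts, so all but at most $2p-2$ of its slots are pure. The estimate formed from the true labels is therefore within $2p/R$ of $(u,x)$. It lies in $D$, by Lemma~\ref{lem:reliable} and the choice of $R$. The circuit uses this estimate with its coordinates renamed by $\rho^{-1}$, and $\Phi$ and $\Gamma$ commute with that renaming. So the number whose sign decides whether $\nu\in B_i$ differs from $e^i_{\rho(\nu)}$ by at most
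\[
(\Lambda+1)\frac{2p}R+\frac\delta{2p}\le\frac\delta p .
\]
It follows that $c\in\rho(B_i)$ and $c'\notin\rho(B_i)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sound}]
By Lemma~\ref{lem:reliable}, $(u,x)\in D$. Suppose that $\|e^i\|>\delta$ for some $i$. The coordinates of $e^i$ sum to zero, so there are $c,c'$ as in Lemma~\ref{lem:encoder}. At most an $\eta$ fraction of the encoders are unreliable, and each output has mass at most $8p^2$. Hence
\[
\val{o_i}_c-\val{o_i}_{c'}\ge1-O(\eta).
\]
For $i=0$, this contradicts the free agent's constraint $\|\val{o_0}\|\le8p^2\eps$. For $i\ge1$, Lemma~\ref{lem:tight} gives $x^i_c-x^i_{c'}\ge4\lambda-O(\eta)>2\lambda$. But $e^i_c>e^i_{c'}$ means that $x^i_c-x^i_{c'}<\Phi^i_c-\Phi^i_{c'}\le2\lambda$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Membership is Theorem~\ref{thm:member}. For hardness, start from \lonely\ (Theorem~\ref{thm:lonely}), build the signed instance, and apply Lemma~\ref{lem:twoblock}. The resulting error $\eps_p$ depends only on $p$. From a solution we compute the rational point $(u,x)$. By Theorem~\ref{thm:sound} and Proposition~\ref{prop:system}, it yields an unmatched element.
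\end{proof}

\section{Necklace Splitting and Single-Block Valuations}\label{sec:necklace}

\subsection{From Consensus Division to Necklace Splitting}

We use the discretization of \cite{FG18}, allowing some slack. Given measures $\mu_1,\dots,\mu_n$ and an integer $B$, place $B$ beads of colour $i$ at points where the distribution function of $\mu_i$ equals $(k-\frac12)/B$, for $k=1,\dots,B$. Order all the beads by position, breaking ties arbitrarily.

\begin{lemma}\label{lem:beads}
Suppose that a division of this necklace has at most $(p-1)n$ cuts, and that the number of beads of each colour with each label is within $t$ of $B/p$. Then we obtain a solution for the measures with error $2(t+pn)/B$.
\end{lemma}

\begin{proof}
Put each cut between the positions of the two beads it separates. The number of beads of colour $i$ before a cut differs by at most $1/2$ from $B$ times the $\mu_i$-measure before it. There are at most $pn$ pieces, so $|B\mu_i(A_c)-B/p|\le t+pn$.
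\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:necklace}]
Apply Lemma~\ref{lem:beads} to the instances of Theorem~\ref{thm:main}, with $t=0$ and $B=p\lceil2n/\eps_p\rceil$. Membership is Theorem~\ref{thm:member}.
\end{proof}

\subsection{From necklaces to single-block valuations}

Now let $p=2$, and call the labels $+1$ and $-1$. Take an instance of $\eps_2$-\ch\ with $n$ agents, and form its necklace with $B=\lceil8n/\eps_2\rceil$. By Lemma~\ref{lem:beads}, it suffices to find labels $e_b\in\{\pm1\}$ for the $\ell=nB$ beads, with at most $n$ sign changes, such that
\begin{equation}\label{eq:goal}
\Big|\sum_{b\text{ of colour }i}e_b\Big|\le2n+1\qquad\text{for every }i .
\end{equation}

\paragraph{Construction.}
Represent bead $b$ by the interval $[b-1,b]$. To the right of $[0,\ell]$ place one \emph{relay} for each bead, consecutively and in order. A relay consists of six intervals with endpoints $a_0<\dots<a_6$:
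\[
\underbrace{[a_0,a_1]}_{\text{spacer}}\ \
\underbrace{[a_1,a_2]}_{\text{head}}\ \
\underbrace{[a_2,a_3]}_{\text{spacer}}\ \
\underbrace{[a_3,a_4]}_{\text{copy}}\ \
\underbrace{[a_4,a_5]}_{\text{spacer}}\ \
\underbrace{[a_5,a_6]}_{\text{tail}}.
\]
The spacers have length $2\ell+5$, and the other three intervals have length $1$.

To \emph{tie} two points means to add an agent who is uniform on the interval between them. For the relay of bead $b$ we add four ties:
\begin{itemize}
\item $a_1$ to $b-1$, and $a_6$ to $b$;
\item $a_2$ to $a_5$;
\item $a_3$ to the point $a_4$ of the previous relay of the same colour, or to $0$ if there is none.
\end{itemize}
For each colour, we also tie the point $a_4$ of its last relay to $0$. There are $n'=4\ell+n$ agents in all.

Let $W=O(\ell^2)$ be the length of the domain, and put $\tau=1/(10B)$ and $\eps=\tau/W$. Then $1/\eps=O(n'^3)$. Fix an $\eps$-solution, and let $f(t)$ be the integral of its labelling over $[0,t]$. The values of $f$ at two tied points differ by at most $\tau$. Call $f(t')-f(t)$ the \emph{increment} of $[t,t']$.

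\begin{lemma}\label{lem:relay}
The interior of every relay contains at least four cuts. If it contains exactly four, and its bead is pure with label $e$, then its copy has increment $-e$.
\end{lemma}

\begin{proof}
We have $|f|\le\ell$ on $[0,\ell]$. The ties give $|f|\le\ell+\tau$ at $a_0,a_1,a_6$, and hence $|f|\le\ell+1+\tau$ at $a_2,a_5$. By induction along the relays of one colour, $|f|\le B(1+\tau)\le\ell+1$ at $a_3,a_4$. So $f$ changes by at most $2\ell+4$ across a spacer, and every spacer has a cut in its interior.

Let $s$ be the sum of the increments of the head and the tail. Then
\[
s=\big(f(a_6)-f(a_1)\big)-\big(f(a_5)-f(a_2)\big),
\]
so $s$ is within $3\tau\le0.3$ of the increment of the bead. In particular $|s|<2$. If there were only three cuts, the head and tail would be pure and separated by two cuts, giving $|s|=2$. So there are at least four.

Now suppose that there are exactly four, and that the bead is pure with label $e$. Then $|s-e|\le0.3$. If the head and tail were both pure, $s$ would be $0$ or $\pm2$. So the fourth cut is in the interior of one of them, which then has increment in $(-1,1)$. The other is pure, and its label must be $e$, since otherwise $es<0$. The copy is pure and is separated from that interval by exactly one cut, so it has label $-e$.
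\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
There are at most $4\ell+n$ cuts. By Lemma~\ref{lem:relay}, the number of cuts in $(0,\ell)$ plus the number of relays with more than four cuts is at most $n$. Let $e_b$ be the label just to the right of the midpoint of bead $b$. This sequence has at most $n$ sign changes.

Let $d_b\in[-1,1]$ be the increment of the copy of bead $b$. Then $d_b=-e_b$ for all but at most $n$ beads. For each colour, $B+1$ ties join its copies into a chain that begins and ends at $0$. So the sum of the $d_b$ over that colour has absolute value at most $(B+1)\tau\le1$. This gives \eqref{eq:goal}. Hardness follows from Theorem~\ref{thm:main}, and membership from Theorem~\ref{thm:member}.
\end{proof}

The padding argument of \cite{FFGZ,FHSZ23} strengthens these results.

\begin{corollary}
Fix $\beta\in(0,1)$. Theorems~\ref{thm:main}, \ref{thm:necklace} and~\ref{thm:single} remain true when $n^{1-\beta}$ additional cuts are allowed, where $n$ is the number of agents or colours. In Theorem~\ref{thm:single} we may also take $\eps=n^{-\beta}$.
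\end{corollary}

\begin{proof}
Place $t$ copies of an instance with $n_0$ agents side by side, so that $n=tn_0$. For a suitable polynomial $t$ we have $n^{1-\beta}<t$, and then some copy contains at most $(p-1)n_0$ cuts. In the single-block case, take $t$ so large that $n^{-\beta}$ is also below the error required for one copy.
\end{proof}

\section{Conclusions}

Consensus division and necklace splitting are now classified for every prime number of parts. Composite numbers of parts remain open. Our spreading gadget does not handle them, because a set of labels whose size divides the number of parts can stay consecutive in every comb. We also leave open the single-block case for odd $p$, where crossing a spacer no longer determines the next label, and the largest constant error for which each problem is hard.

\end{document}
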